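\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\E{\mathbb E}\def\P{\mathbb P}
\def\W{\mathbb W}\def\TT{\mathbb T}\def\d{{\rm d}}\def\e{{\rm e}}
\def\Lip{{\rm Lip}}\def\vv{\varepsilon}\def\1{\mathbf 1}

\title{\bf Exact Wasserstein Asymptotics for Empirical Measures of Random Walks on Compact Lie Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a compact connected Lie group of dimension $d\ge3$, and consider a random walk whose steps generate a dense subgroup. We study the $p$-Wasserstein distance between its empirical measure and the Haar measure. For semisimple $G$ we determine the almost sure asymptotics, including the constant, for every step distribution and every $1\le p\le\infty$. The constant depends only on $d$, $p$ and the return probability of the walk. No spectral gap or Diophantine condition is assumed. For general $G$ the same result holds under a Diophantine condition on the characters, and the critical exponent in this condition is $d$. For $p=\infty$ the constant is explicit, and the distance is asymptotic to the covering radius.
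\end{abstract}

\section{Introduction and Main Results}

Let $G$ be a compact connected Lie group of dimension $d$ with identity $e$. We fix a bi-invariant Riemannian metric of total volume one, with distance $\rho$ and volume measure $\mu$. For measures $\nu_0,\nu_1$ of equal mass and $1\le p\le\infty$, the Wasserstein distance is
$$\W_p(\nu_0,\nu_1):=\inf_\pi\|\rho\|_{L^p(\pi)},$$
where $\pi$ runs over the couplings of $\nu_0$ and $\nu_1$. Let $X_1,X_2,\ldots$ be i.i.d. elements of $G$ with law $\nu$. We always assume that $\nu$ is \emph{adapted}, that is, its support generates a dense subgroup. Set
$$S_0=e,\qquad S_j=X_j\cdots X_1,\qquad \mu_n=\frac1n\sum_{j=1}^n\delta_{S_j}.$$
Adaptedness is necessary and sufficient for $\mu_n\to\mu$ almost surely. We are interested in the speed of this convergence.

On the circle the speed depends on arithmetic. Wu and Zhu \cite{WZ} considered steps that are random integer multiples of an irrational $\alpha$. They assumed that $\|q\alpha\|\ge cq^{-\gamma}$, where $\|\cdot\|$ is the distance to $\Z$, and that the characteristic function of the multiplier satisfies $|1-\varphi(x)|\ge c|x|^\beta$ near $0$. They showed that $\E[\W_p(\mu_n,\mu)]$ has the order $n^{-1/2}$ of an i.i.d. sample when $\beta\gamma<2$, and can be as large as $n^{-1/(\beta\gamma)}$ when $\beta\gamma>2$. Berkes and Borda \cite{BB} had found the same transition for the discrepancy.

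From now on $d\ge3$, so the only nontrivial groups left out are $\TT$ and $\TT^2$. A measure with $n$ atoms is at distance at least $cn^{-1/d}$ from $\mu$. Borda \cite{Bor} proved that a random walk attains this rate in $\W_2$ if $\nu$ has a spectral gap. For semisimple groups such a gap is known when the generators have algebraic entries \cite{BG,BdS}, and the spectral gap conjecture predicts it for all adapted aperiodic $\nu$. Borda pointed out that the conjecture would give the optimal rate from these qualitative hypotheses alone. Without it he obtained the rate up to a power of $\log n$.

We prove this consequence of the conjecture unconditionally, for all $p<\infty$, and we identify the limit. We also settle the case $p=\infty$. The walk enters the answer only through its return probability
$$\theta:=\P(S_j=e\text{ for some }j\ge1).$$
For $0\le\theta<1$, take a Poisson process of intensity $1-\theta$ in $\R^d$ and give its points independent weights, equal to $k\ge1$ with probability $(1-\theta)\theta^{k-1}$. This defines a stationary ergodic random measure $\Pi$ of intensity one. Write $\xi-v$ for the translate of a measure $\xi$ that brings $v$ to the origin. The Palm version $\Pi^0$ is defined by $\E F(\Pi^0)=\E\int_{[0,1]^d}F(\Pi-v)\,\Pi(\d v)$. Put
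\begin{equation}\label{const}
c_{d,p}(\theta):=\inf\big\{(\E|V|^p)^{1/p}\,;\ \Pi-V\text{ has the law of }\Pi^0\big\},
\end{equation}
where $V$ is any random vector defined jointly with $\Pi$. Such a $V$ is called an extra head scheme \cite{HP}. For $\theta=0$, $c_{d,p}^p$ is the mean cost of transporting Lebesgue measure to the Poisson process, studied in \cite{HS}. Finally, let $v_d$ be the volume of the unit ball of $\R^d$, and let $h_n:=\max_{x\in G}\min_{1\le j\le n}\rho(x,S_j)$ be the covering radius.

\begin{thm}\label{TH1}
Let $G$ be semisimple and let $\nu$ be any adapted probability measure. Then $\theta<1$, and with probability $1$,
\begin{equation}\label{finite}
\lim_{n\to\infty}n^{1/d}\,\W_p(\mu_n,\mu)=c_{d,p}(\theta)\in(0,\infty),\qquad 1\le p<\infty,
\end{equation}
\begin{equation}\label{infinite}
\lim_{n\to\infty}\frac{n\,\W_\infty(\mu_n,\mu)^d}{\log n}=\lim_{n\to\infty}\frac{n\,h_n^d}{\log n}=\frac1{(1-\theta)v_d}.
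\end{equation}
The convergence in \eqref{finite} also holds in $L^q(\P)$ for every $q<\infty$.
\end{thm}

A general group may have nontrivial characters, that is, continuous homomorphisms $\chi$ onto the unit circle. They are the only source of arithmetic obstructions. For $\kappa>0$ consider the condition
\begin{equation}\label{D}
|1-\E\chi(X_1)|\ge c\,\Lip(\chi)^{-\kappa}\quad\text{for some $c>0$ and all characters }\chi\ne1 .
\end{equation}

\begin{thm}\label{TH2}
Let $d\ge3$ and let $\nu$ be adapted. If \eqref{D} holds for some $\kappa<d$, then all the conclusions of Theorem \ref{TH1} hold.
\end{thm}

A semisimple group has $d\ge3$ and no nontrivial characters, so Theorem \ref{TH2} contains Theorem \ref{TH1}. It fails for $\kappa=d$, as we show in Section \ref{S2}. The next result gives the exponent of convergence for every adapted walk.

\begin{thm}\label{TH3}
Let $d\ge3$, let $\nu$ be adapted, and let $\kappa_*\in[0,\infty]$ be the infimum of those $\kappa$ for which \eqref{D} holds. Then for $1\le p\le\infty$,
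$$\limsup_{n\to\infty}\frac{\log\E[\W_p(\mu_n,\mu)]}{\log n}=-\frac1{d\vee\kappa_*}.$$
\end{thm}

For the model of \cite{WZ} in higher dimension, the critical value $2$ is thus replaced by $d$.

\begin{cor}\label{Cor}
Let $d\ge3$, and let $\alpha\in\R^d$ satisfy $\|m\cdot\alpha\|\ge c|m|^{-\gamma}$ for $m\in\Z^d\setminus\{0\}$. Let $Y_1,Y_2,\ldots$ be i.i.d. integers whose characteristic function satisfies $|1-\varphi(x)|\ge c|x|^\beta$ near $0$. If $\beta\gamma<d$, then \eqref{finite} and \eqref{infinite} hold for the walk $(Y_1+\cdots+Y_j)\alpha$ on $\TT^d$, with $\theta$ the return probability of the integer walk. In particular, this applies to almost every $\alpha$ when $\beta<1$.
\end{cor}

For i.i.d. points in a cube, the existence of a limit as in \eqref{finite} is proved in \cite{BaBo,GT}. Huesmann and Wachtel \cite{HW} recently showed that such limits agree under different boundary conditions, by comparison with a stationary optimizer. Our argument for finite $p$ rests on a comparison of the same kind. For $p=\infty$ and i.i.d. points, the order $(\log n/n)^{1/d}$ is due to Shor and Yukich \cite{SY} (see also \cite{GS}), and the covering radius is described by Janson \cite{J}. We are not aware of an earlier determination of the constant for $\W_\infty$, even in the i.i.d. case $\nu=\mu$.

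In place of a spectral gap we use the polylogarithmic gap of Varj\'u \cite{Var}. Applied at the scale $n^{-1/d}$, it loses a logarithm. We apply it instead, at each time $t$, at a scale on which the walk has already mixed by time $t$. This bounds the probability of a near return by a summable function of $t$, uniformly over all finer scales. Only exact returns survive in the limit, and the walk looks locally like $\Pi$. Large scales are handled by the PDE approach of \cite{AST,L17,Peyre}. For $p=\infty$ we verify Hall's condition, using the Brunn--Minkowski inequality for small sets and a perimeter estimate for large ones.

\medskip
\textbf{Structure of the paper.} Section \ref{S2} turns \eqref{D} into a resolvent estimate and gives examples. Section \ref{S3} contains the transport inequalities, the mixing estimates and the local statistics of the walk. The upper bounds in Theorems \ref{TH2} and \ref{TH3} are proved in Section \ref{S4}, and the lower bounds in Section \ref{S5}. Positive constants $c,C$ may depend on $G$, $\nu$ and the fixed exponents, and may change from line to line.

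\section{More about the assumption on $\nu$ and examples}\label{S2}

Let $Tf(x)=\E f(X_1x)$, and let $V_\lambda$ be the eigenspace of $-\Delta$ with eigenvalue $\lambda$. Translations are isometries, so $T$ preserves $V_\lambda$.

We use the following theorem of Varj\'u \cite{Var}. Let $K$ be a compact connected semisimple Lie group. For a probability measure $\nu'$ on $K$, let ${\rm gap}_R(\nu')$ be the minimum of $1-\|\int\varpi\,\d\nu'\|$ over the nontrivial irreducible unitary representations $\varpi$ whose highest weight has norm at most $R$. Then there are $c,A,R_0$, depending only on $K$, such that
\begin{equation}\label{varju}
{\rm gap}_R(\nu')\ge c\,{\rm gap}_{R_0}(\nu')(\log R)^{-A},\qquad R\ge R_0.
\end{equation}

\begin{prp}\label{resolvent}
If $\nu$ is adapted and satisfies \eqref{D}, then $\|(I-T)^{-1}\|_{V_\lambda}\le C\lambda^{\kappa/2}$ for every eigenvalue $\lambda>0$.
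\end{prp}

\begin{proof}
Split $V_\lambda$ into irreducible representations $\varpi$ under left translation. A character in $V_\lambda$ has Lipschitz constant $\sqrt\lambda$, so \eqref{D} covers the one-dimensional ones. Any other $\varpi$ restricts to a nontrivial irreducible representation of the semisimple group $K=[G,G]$, with highest weight $O(\sqrt\lambda)$.

Let $\check\nu$ be the law of $X_1^{-1}$. Let $W,W'$ be independent products of $l$ independent steps of law $(\delta_e+\nu+\check\nu)/3$, and let $\nu_l$ be the law of their commutator. The supports of $\nu_l$ increase with $l$, and their union generates a dense subgroup of $K$. Hence, for some $l$, none of the finitely many representations in ${\rm gap}_{R_0}$ has a nonzero vector fixed by ${\rm supp}\,\nu_l$. Thus $\nu'=(\delta_e+\nu_l)/2$ has ${\rm gap}_{R_0}(\nu')>0$. For a unit vector $u$, \eqref{varju} and the triangle inequality along words give
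$$\frac{c}{\log^A(2+\lambda)}\le\int\|\varpi(g)u-u\|^2\,\d\nu'\le C\int\|\varpi(g)u-u\|^2\,\d\nu=2C\,{\rm Re}\langle(I-T)u,u\rangle.$$
The right side is at most $2C\|(I-T)u\|$, which completes the proof.
\end{proof}

We now give some examples. Suppose that $k\ge2$ elements freely generate a dense subgroup of ${\rm SU}(2)$, and that $\nu$ is uniform on them and their inverses. Then $\theta=1/(2k-1)$, so
$$\frac{n\,\W_\infty(\mu_n,\mu)^3}{\log n}\longrightarrow\frac3{4\pi}\cdot\frac{2k-1}{2k-2}\qquad\text{a.s.},$$
however well the generators are approximated by tuples satisfying relations.

In Corollary \ref{Cor}, \cite[Proposition 2.1]{WZ} gives an integer $q\ge1$ with $|1-\varphi(2\pi x)|\ge c\|qx\|^\beta$ on $\R$. Hence the walk is adapted and satisfies \eqref{D} with $\kappa=\beta\gamma$. Almost every $\alpha$ admits every $\gamma>d$. The corollary therefore follows from Theorem \ref{TH2}.

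Finally, let $\nu$ be uniform on $\pm\alpha_1,\ldots,\pm\alpha_k\in\TT^d$. The left side of \eqref{D} is then comparable to $\max_i\|m\cdot\alpha_i\|^2$. By the Borel--Cantelli lemma, almost every tuple satisfies \eqref{D} for all $\kappa>2d/k$. For $k\ge3$, Theorem \ref{TH2} applies with $\theta$ equal to P\'olya's return probability in $\Z^k$. For $k=2$, a badly approximable system \cite{Sch} satisfies \eqref{D} with $\kappa=d$. But a planar walk visits $O(n/\log n)$ sites in expectation \cite{DE}, so $\E[\W_1(\mu_n,\mu)]\ge c(\log n/n)^{1/d}$. Thus Theorem \ref{TH2} fails at $\kappa=d$.

\section{Preliminaries}\label{S3}

\subsection{The heat semigroup and transport inequalities}

Identify the Lie algebra with $\R^d$. Every element of $G$ has the form $\exp v$ with $|v|=\rho(e,\exp v)$. We define $\nabla\psi(x)\cdot v$ as the derivative of $\psi(\exp(sv)x)$ at $s=0$. The semigroup $P_t=\e^{t\Delta}$ commutes with translations and with $\nabla$. Its kernel satisfies the standard bounds (see e.g. \cite{LY})
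\begin{equation}\label{heat}
p_{r^2}\ge cr^{-d}\1_{\{\rho\le r\}},\qquad p_{r^2}+r|\nabla p_{r^2}|\le Cr^{-d}\e^{-c\rho^2/r^2},\qquad 0<r\le1.
\end{equation}
We can write $P_{r^2}\psi(x)=\E\psi(\exp(rU_r)x)$, where $U_r$ has uniformly bounded moments and converges in law to a Gaussian vector as $r\to0$. We also fix a smooth radial probability density $\omega$ supported in the unit ball, and set
$$\omega_\delta=\delta^{-d}\omega(\cdot/\delta),\qquad A_r\psi(x)=\int\psi(\exp(rv)x)\,\omega(v)\,\d v.$$
Both $P_t$ and $A_r$ act on measures, and we identify an absolutely continuous measure with its density.

Let $p'$ be the exponent conjugate to $p$. For $h$ of mean zero put
$$\|h\|_{-1,p}:=\sup\Big\{\int\psi h\,\d\mu\,;\ \psi\text{ Lipschitz},\ \|\nabla\psi\|_{p'}\le1\Big\}.$$
Averages of translations, such as $P_t$ and $A_r$, do not increase this norm. The following estimates are well known (cf. \cite{L17,Peyre,GT}).

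\begin{lem}\label{transport}
\begin{enumerate}[(i)]
\item Let $f,f'\ge0$ have equal mass. If $f'\ge\vv$ and $p<\infty$, then $\W_p(f,f')\le p\,\vv^{-1/p'}\|f-f'\|_{-1,p}$. If $f,f'\ge1/2$, then $\W_\infty(f,f')\le2\|f-f'\|_{-1,\infty}$.
\item For $1\le p\le\infty$ and $r\le1$ we have $\|h-P_{r^2}h\|_{-1,p}\le Cr\|h\|_p$, and
$$\|P_{r^2}\mu_n-1\|_{-1,p}\le C\sum_{k\ge0,\ 2^kr\le1}2^kr\,\|P_{4^kr^2}\mu_n-1\|_p.$$
\item If $p<\infty$ and a measure $\pi$ on $G\times G$ has marginal densities $\pi_1,\pi_2\le M$, then $\|\pi_2-\pi_1\|_{-1,p}\le C_M\|\rho\|_{L^p(\pi)}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) For $p=1$ this is the Kantorovich duality. For $p>1$, the Hahn--Banach theorem gives a vector field with divergence $f-f'$ and $L^p$ norm $\|f-f'\|_{-1,p}$. Use it in the Benamou--Brenier formula along $(1-s)f+sf'$. This density is at least $s\vv$ in the first case. In the second it is at least $1/2$, and we let $p\to\infty$.

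(ii) For Lipschitz $\psi$ and almost every $x$,
\begin{equation}\label{path}
|\psi(\exp(v)x)-\psi(x)|\le|v|\int_0^1|\nabla\psi|(\exp(sv)x)\,\d s.
\end{equation}
Averaging over $v$ and using duality gives the first bound. It also gives $\|h\|_{-1,p}\le C\|h\|_p$ for $h$ of mean zero. The second bound follows by telescoping.

(iii) Use $|\psi(x)-\psi(y)|\le C\rho(x,y)\big(\mathcal M|\nabla\psi|(x)+\mathcal M|\nabla\psi|(y)\big)$, where $\mathcal M$ is the Hardy--Littlewood maximal operator \cite{HK}. Then apply H\"older's inequality and the boundedness of $\mathcal M$ on $L^{p'}$.
\end{proof}

\subsection{Mixing at a random time}

Assume \eqref{D}. Fix $\sigma>\kappa\vee1$ with $\sigma\ne d$, and an integer $m$ with $m(1-\kappa/\sigma)\ge2+d/\sigma$. Let $\tau_t$ be a sum of $m$ independent geometric variables on $\{0,1,\ldots\}$ with mean $t$, independent of the walk. Then
$$K_t:=\E\,T^{\tau_t}=(I+t(I-T))^{-m}.$$
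Using a random time avoids any assumption of symmetry or aperiodicity.

\begin{lem}\label{mixing}
Let $t\ge1$ and $x,y\in G$.
\begin{enumerate}[(i)]
\item For $t^{-1/\sigma}\le r\le1$ we have $|\E\,p_{r^2}(S_{\tau_t}x,y)-1|\le Ct^{-2}$. For every $r>0$,
\begin{equation}\label{ball}
\P\big(S_{\tau_t}x\in B(y,r)\big)\le C(r^d+t^{-d/\sigma}).
\end{equation}
\item There is a walk $(Z_j')_{j\ge0}$ with step law $\nu$ and initial law $\mu$ such that $\delta_t:=\rho(S_{\tau_t+j}x,Z'_j)$ does not depend on $j$, and $\E\delta_t\le Ct^{-1/\sigma}$.
\item Suppose that $b:=d/\sigma-1>0$. For $r>0$ and integers $N\ge J\ge1$, $l\ge0$,
\begin{equation}\label{visits}
\sum_{j=N}^{N+l}\P\big(S_jx\in B(y,r)\big)\le C\big((J+l)r^d+J^{-b}\big).
\end{equation}
In particular $\theta<1$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The contraction $R_t=(I+t(I-T))^{-1}$ satisfies $R_t=t^{-1}(I-T)^{-1}(I-R_t)$. By Proposition \ref{resolvent}, $\|K_t\|_{V_\lambda}\le(C\lambda^{\kappa/2}/t)^m$. By homogeneity, evaluation at any point has norm $(\dim V_\lambda)^{1/2}$ on $V_\lambda$. Hence
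$$|\E\,p_{r^2}(S_{\tau_t}x,y)-1|\le Ct^{-m}\sum_{\lambda>0}\lambda^{m\kappa/2}\e^{-\lambda r^2}\dim V_\lambda\le Ct^{-m}r^{-d-m\kappa}\le Ct^{-2}.$$
For \eqref{ball}, enlarge the ball to radius $r\vee t^{-1/\sigma}$ and use \eqref{heat}.

(ii) By (i), smoothing the law of $S_{\tau_t}x$ at scale $t^{-1/\sigma}$ gives the density $1+O(t^{-2})$. This law is therefore within $Ct^{-1/\sigma}$ of $\mu$ in $\W_1$. Choose $Z_0'$ by an optimal coupling, and drive $Z'$ by the steps after time $\tau_t$. These steps are isometries.

(iii) We have $\P(\tau_t=j)=\binom{j+m-1}{m-1}t^j(1+t)^{-j-m}\ge c/t$ for $t\le j\le2t$. By \eqref{ball}, the sum over these $j$ is at most $C(tr^d+t^{-b})$. Summing over $t=J,2J,4J,\ldots$ proves the case $N=J$. The general case follows by the Markov property at time $N-J$. Letting $r\to0$ gives $\sum_j\P(S_j=e)<\infty$.
\end{proof}

We shall use Khasminskii's lemma. If $f\ge0$ and $\sup_x\E\sum_{j=0}^Nf(S_jx)\le a$, then
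\begin{equation}\label{khas}
\E\Big(\sum_{j=0}^Nf(S_jx)\Big)^k\le k!\,a^k,\qquad k\ge1.
\end{equation}
To see this, expand the power, order the times and apply the Markov property.

\begin{lem}\label{bernstein}
Let $D=d\vee\sigma$. For $r\le1$ with $nr^D\ge1$, $y\in G$ and $a>0$,
\begin{equation}\label{bern}
\P\big(|P_{r^2}\mu_n(y)-1|>a\big)\le C\exp\big(-cnr^D(a\wedge a^2)\big).
\end{equation}
For large $n$, with probability at least $1-n^{-2}$,
\begin{equation}\label{sup}
\|P_{r^2}\mu_n-1\|_\infty\le C\sqrt{\frac{\log n}{nr^D}}\qquad\text{for all }\ \Big(\frac{\log n}n\Big)^{1/D}\le r\le1.
\end{equation}
\end{lem}

\begin{proof}
Let $f=p_{r^2}(\cdot,y)$. By \eqref{heat} and \eqref{ball}, $K_tf\le Cr^{-d}(1\wedge t^{-d/\sigma})$ for $t\le r^{-\sigma}$. For larger $t$ we have $|K_tf-1|\le Ct^{-2}$. Therefore the continuous function
$$u=(m-1)\int_0^\infty K_t(f-1)\,\d t$$
satisfies $\|u\|_\infty\le CN$, where $N=\lceil r^{-D}\rceil$. Since $\frac{\d}{\d t}R_t^{m-1}=-(m-1)(I-T)K_t$, it solves $(I-T)u=f-1$. In particular $\sup_x\E\sum_{j=0}^Nf(S_jx)\le CN$.

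Divide $\{1,\ldots,n\}$ into $\lceil n/N\rceil$ blocks $[k,k')$ of length at most $N$. The variables
$$Y=N^{-1}\Big(\sum_{k\le j<k'}(f(S_j)-1)+u(S_{k'})-u(S_k)\Big)$$
are martingale differences. By \eqref{khas} they have a uniformly bounded conditional exponential moment. Hence the conditional expectation of $\e^{sY}$ is at most $\e^{Cs^2}$ for $|s|\le c$. Their sum equals $\frac nN(P_{r^2}\mu_n(y)-1)+O(1)$, and Chernoff's bound gives \eqref{bern}.

For \eqref{sup}, take a union bound over dyadic $r$ and over $y$ in an $n^{-3}$-net. This suffices because $P_{r^2}\mu_n$ is $Cn^2$-Lipschitz and the left side of \eqref{sup} is nonincreasing in $r$.
\end{proof}

For the rest of this section we assume $\kappa<\sigma<d$.

\begin{lem}\label{conc}
There is $\vv>0$ with the following property. Suppose that a symmetric function $F$ on $G^n$ satisfies
\begin{equation}\label{lip}
|F(z)-F(z')|\le\frac1n\sum_{j=1}^n\big(1\wedge n^{1/d}\rho(z_j,z_j')\big).
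\end{equation}
Then $F=F(S_1,\ldots,S_n)$ satisfies $\P(|F-\E F|>n^{-\vv})\le2\exp(-cn^{2\vv})$.
\end{lem}

\begin{proof}
Let $t=\lceil n^{1-4\vv}\rceil$, with $\vv$ so small that $n^{1/d}t^{-1/\sigma}\le t/n$. Let $F_k$ be the average of $F(S_1,\ldots,S_k,Z_1',\ldots,Z'_{n-k})$ over an independent stationary walk $Z'$. Apply Lemma \ref{mixing}(ii) at time $k$. The coupling matches all but at most $\tau_t$ of the remaining points at distance $\delta_t$, so
$$\big|\E[F\mid S_1,\ldots,S_k]-F_k\big|\le\E\tau_t/n+n^{1/d}\E\delta_t\le Ct/n.$$
By stationarity, $|F_{k'}-F_k|\le|k'-k|/n$. Thus the Doob martingale of $F$, sampled every $t$ steps, has $\lceil n/t\rceil$ increments of size $O(t/n)$. Azuma's inequality completes the proof.
\end{proof}

\subsection{Local statistics of the walk}

Call $g\in C_c^1(\R^d)$ \emph{admissible} if $\theta\e^{\max g}<1$. For such $g$ we have $\E\e^{\Pi(g)}=\e^{\Phi(g)}$, where
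$$\Phi(g)=\int\phi(g(v))\,\d v,\qquad\phi(s)=\frac{(1-\theta)(\e^s-1)}{1-\theta\e^s}.$$
For small $r$ define $g_r$ on $G$ by $g_r(\exp(rv))=g(v)$ near $e$, and by $0$ elsewhere. Set
$$\Psi_x(N)=\E\exp\sum_{j=1}^Ng_r(S_jx),\qquad\Psi(N)=\int\Psi_x(N)\,\d\mu(x).$$

\begin{lem}\label{laplace}
Let $g$ be admissible and let $r\to0$.
\begin{enumerate}[(i)]
\item If $Nr^d\to a<\infty$, then $\Psi(N)\to\e^{a\Phi(g)}$.
\item If $Nr^d\to\infty$, then $\sup_x\Psi_x(N)\le\exp\big((\Phi(g)+o(1))Nr^d\big)$.
\end{enumerate}
\end{lem}

\begin{proof}
Constants in this proof may depend on $g$. Let $B=B(e,Cr)$ contain the support of $g_r$. Choose $\theta'>\theta$ and $s>\max g$ with $\theta'\e^s<1$. By \eqref{visits}, a walk started in $B$ returns to $B$ within $a_0r^{-d}$ steps with probability at most
$$\P\big(\rho(e,S_j)\le2Cr\text{ for some }1\le j\le J\big)+C'(a_0+J^{-b}).$$
This is below $\theta'$ if $J$ is large, $a_0$ is small and then $r$ is small. So from any starting point, more than $k$ visits to $B$ in this time have probability at most $\theta'^k$. By the Markov property, the number $\mathcal N$ of visits in $ar^{-d}$ steps satisfies
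\begin{equation}\label{UI}
\E\e^{s\mathcal N}\le C_a,\quad\text{uniformly in the starting point.}
\end{equation}
This gives the uniform integrability needed below.

Fix $a$ and $J$, and let $J\le N\le ar^{-d}$. Apply Lemma \ref{mixing}(ii) at time $J$ with $t=r^{-\sigma'}$, where $\sigma<\sigma'<d$. The resulting stationary walk $Z'$ is independent of the first $J$ steps. Consider
$$\sum_{j=1}^Ng_r(S_jx)-\sum_{j=1}^Jg_r(S_jx)-\sum_{j=1}^Ng_r(Z_j').$$
It consists of sums of $\pm g_r(S_jx)$ over the windows $(J,J+\tau_t]$ and $(N,N+J+\tau_t]$, and of the coupling error. By \eqref{visits}, the two sums have $L^1$ norm at most $CJ^{-b}+o(1)$. On $\{\delta_t\le r\}$, the coupling error is at most $C\delta_t/r$ times the number of visits of $Z'$ to a ball of radius $O(r)$. It therefore tends to $0$ in probability. Hence
\begin{equation}\label{factor}
\Psi_x(N)=\Psi_x(J)\Psi(N)+\bar o(1).
\end{equation}
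Here $\bar o(1)$ tends to $0$, uniformly in $x$ and $N$, as $r\to0$ and then $J\to\infty$.

Let $x\in B$. Outside an event of probability $o(1)$, the only visits to $B$ up to time $J$ occur when $S_j=e$. The total number of such returns equals $k\ge0$ with probability $(1-\theta)\theta^k$. Thus $\Psi_x(J)=(1-\theta)/(1-\theta\e^{g_r(x)})+\bar o(1)$. By stationarity and \eqref{factor},
$$\Psi(N+1)-\Psi(N)=\int(\e^{g_r(x)}-1)\Psi_x(N)\,\d\mu(x)=r^d\big(\Phi(g)\Psi(N)+\bar o(1)\big).$$
Since $\Psi(N)\to1$ for $N\le J$, solving this recursion gives (i).

By \eqref{UI}, $\Psi_x(J)\le C_1$. So (i) and \eqref{factor} give $\sup_x\Psi_x(\lfloor ar^{-d}\rfloor)\le2C_1\e^{a\Phi(g)}$ for small $r$. Apply this on successive blocks of time, use \eqref{UI} on the last incomplete block, and let $a\to\infty$. This proves (ii).
\end{proof}

We first apply the lemma at the scale $\ell=n^{-1/d}$. Write $v\cdot x=\exp(\ell v)x$ and $Q_L=P_{L^2\ell^2}$. Let $\xi_n^x$ be the measure $n\mu_n$ read in the chart $v\mapsto v\cdot x$, restricted to the injectivity ball. Measures on $\R^d$ carry the vague topology. In these coordinates the group law converges to addition, locally uniformly. Hence, for bounded $v$, the atoms of $\xi_n^{v\cdot x}$ in a bounded set are those of $\xi_n^x-v$ moved by $O(\ell)$. We use this without further comment when passing to limits.

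\begin{prp}\label{micro}
The following hold with probability $1$.
\begin{enumerate}[(i)]
\item The law of $\xi_n^x$ under $\mu(\d x)$ converges to the law of $\Pi$.
\item For every $q<\infty$, all large $n$ and $1\le L\le n^{1/d}$, we have $\|Q_L\mu_n-1\|_q\le C_qL^{-5/4}$.
\end{enumerate}
\end{prp}

\begin{proof}
For $g\le0$ in $C_c^1$, the functional $\int\e^{\xi_n^x(g)}\d\mu(x)$ satisfies \eqref{lip} up to a constant factor. Its mean is $\Psi(n)$ with $r=\ell$. By Lemmas \ref{conc} and \ref{laplace}, it converges almost surely to $\e^{\Phi(g)}$. A countable dense family of $g$ gives (i).

For $L\ge\log^2n$, (ii) follows from \eqref{sup} and $d\ge3$. For dyadic $L\le\log^2n$, consider
$$\int\big(|Q_L\mu_n-1|\wedge\log^2n\big)^q\,\d\mu.$$
By \eqref{bern} its mean is at most $C_qL^{-qd/2}$. It satisfies \eqref{lip} up to a power of $\log n$, so almost surely it is eventually within $n^{-\vv/2}$ of its mean. The truncation is eventually inactive, since \eqref{sup} and \eqref{heat} give $Q_L\mu_n\le C\log n$.
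\end{proof}

The second application is at the scale $r_n$ defined by
$$(1-\theta)\,v_d\,n\,r_n^d=\log n.$$

\begin{prp}\label{meso}
With probability $1$, the following holds for all $\delta,M>0$. For large $n$, every Borel set $A\subset G$ of diameter at most $Mr_n$ satisfies
$$\Big|\Big(r_n^{-d}\int_AA_{\delta r_n}\mu_n\,\d\mu\Big)^{1/2}-\big(r_n^{-d}\mu(A)\big)^{1/2}\Big|\le(1+\delta)\sqrt{v_d}.$$
\end{prp}

\begin{proof}
Put $I_0=(1-\theta)v_d$, and define measures on $\R^d$ by
$$\zeta_n^x(g)=\frac1{nr_n^d}\sum_{j=1}^ng_{r_n}(S_jx^{-1}).$$
By \eqref{sup} they are eventually locally bounded, uniformly in $x$. We claim that for admissible $g$, almost surely,
\begin{equation}\label{LD}
\limsup_{n\to\infty}\sup_x\zeta_n^x(g)\le\Phi(g)+I_0.
\end{equation}
Fix $\vv>0$ and let $N=N_k=\lceil(1+\vv)^k\rceil$. By Lemma \ref{laplace}(ii),
$$\P\big(\zeta_N^x(g)>\Phi(g)+I_0+\vv\big)\le N^{-1-\vv/I_0+o(1)}.$$
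Suppose that a partial sum $\sum_{j\le n}g_{r_N}(S_jx^{-1})$, with $N_{k-1}<n\le N$, exceeds $(\Phi(g)+I_0+C_g\vv)Nr_N^d$. At the first such time, \eqref{visits} shows that the remaining terms have conditional $L^1$ norm $O(\vv Nr_N^d)$. For $C_g$ large, the event displayed above then has conditional probability at least $1/2$. Such a partial sum thus exists with probability at most $2N^{-1-\vv/I_0+o(1)}$. This is summable over $k$ and over $x$ in an $\vv r_N$-net, which has $O(N)$ points. By local boundedness, moving $x$ to the net, replacing $r_n$ by $r_N$ and changing the normalization alter $\zeta_n^x(g)$ by $O(\vv)$. This proves \eqref{LD}.

Take a countable dense family of admissible $g$, and let $\zeta$ be any subsequential vague limit of measures $\zeta_n^{x_n}$. Let $A$ be a bounded Borel set, of Lebesgue measure $a$, and put $z=\zeta(A)$. If $s<1-\theta$, then $\theta\e^s<1$. Approximating $s\1_A$ in $L^1(\zeta+\d v)$, we get $sz-a\phi(s)\le I_0$. For $s\ne0$,
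$$\frac1{\phi(s)}=\frac1{1-\e^{-s}}-\frac1{1-\theta}\ge\frac1s-\frac1{1-\theta},$$
and both sides have the sign of $s$. Hence $\phi(s)\le s/(1-s/(1-\theta))$. Take $s=(1-\theta)(1-\sqrt{a/z})$, or a limit of such values if $az=0$. We obtain
\begin{equation}\label{hell}
(\sqrt z-\sqrt a)^2\le v_d.
\end{equation}

For fixed $a$, \eqref{hell} confines $z$ to an interval. It therefore also holds for $\omega_\delta*\zeta$, which is an average of translates of $\zeta$. Along the subsequence, the density $A_{\delta r_n}\mu_n$, read in the chart at $x_n$, converges locally uniformly to $\omega_\delta*\zeta$. The density of $r_n^{-d}\mu$ in this chart converges locally uniformly to $1$. So no sequence of sets can violate the assertion.
\end{proof}

\section{Upper bounds}\label{S4}

\subsection{Upper bound in Theorem \ref{TH3}}

We may assume $\kappa_*<\infty$. Let $\sigma>d\vee\kappa_*$ and $r=C_0(\log n/n)^{1/\sigma}$, with $C_0$ large. On the event \eqref{sup} we have $P_{r^2}\mu_n\ge3/4$, and Lemma \ref{transport}(ii) gives $\|P_{r^2}\mu_n-1\|_{-1,\infty}\le Cr$. Restrict the heat kernel to distances at most $r\log n$ and renormalize it. By \eqref{heat}, this changes $P_{r^2}\mu_n$ uniformly by $O(1/n)$. Lemma \ref{transport}(i) now gives $\W_\infty(\mu_n,\mu)\le Cr\log n$. Hence $\E[\W_\infty(\mu_n,\mu)]\le n^{-1/\sigma+o(1)}$, and we let $\sigma$ decrease to $d\vee\kappa_*$.

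\subsection{Upper bound in Theorem \ref{TH2} for finite $p$}\label{S42}

Write $w_p=n^{1/d}\W_p$ and $\|\cdot\|_*=n^{1/d}\|\cdot\|_{-1,p}$. By Lemma \ref{transport},
\begin{equation}\label{apriori}
w_p(\mu_n,\mu)\le C+C\sum_{1\le2^k\le n^{1/d}}2^k\|Q_{2^k}\mu_n-1\|_p.
\end{equation}
By \eqref{bern}, all moments of the right side are bounded in $n$. So convergence in $L^q(\P)$ will follow from almost sure convergence.

Fix a realization satisfying Proposition \ref{micro}. Then \eqref{apriori} is bounded, and
\begin{equation}\label{large}
\|Q_L\mu_n-1\|_*\le CL^{-1/4}.
\end{equation}
Let $V$ be an extra head scheme with $\E|V|^p<\infty$. After reflecting $(\Pi,V)$ in the origin with probability $1/2$, we may assume that $V$ is symmetric. Fix $\delta\in(0,1)$, and let $V'=V+W$, where $W$ is independent with density $\omega_\delta$. Put $f_n=A_{\delta\ell}\mu_n$. Since $f_n\le C_\delta Q_1\mu_n$, this sequence is bounded in every $L^q$. By Lemma \ref{transport}(ii) and \eqref{large}, $\|f_n-1\|_*\le C_\delta$.

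\begin{lem}\label{partial}
For every $\vv\in(0,1)$ and all large $n$, there is a measure $\pi$ on $G\times G$ with marginal densities $\pi_1\le1$ and $\pi_2\le f_n$ such that
$$\int(\rho/\ell)^p\,\d\pi\le\E|V'|^p+\vv,\qquad\|(f_n-\pi_2)-(1-\pi_1)\|_*\le\vv.$$
\end{lem}

\begin{proof}
\emph{Step 1: a continuous rule.} Let $k(\Pi,v)$ be the conditional density of $V'$ given $\Pi$, so that $0\le k\le C_\delta$. Almost surely,
\begin{equation}\label{balance}
\int k(\Pi,v)\,\d v=1,\qquad\int k(\Pi+v,v)\,\d v=(\omega_\delta*\Pi)(0).
\end{equation}
For the second identity, test against a bounded $F(\Pi)$. By stationarity, the left side gives $\E F(\Pi-V')=\E F(\Pi^0-W)$. By Campbell's formula, the right side gives the same.

We choose a large $R$, then a large $L$, and put $\eta=L^{-4p}$. Choose a continuous function $k'(\xi,v)\in[0,C_\delta]$, vanishing for large $|v|$, with
$$\E\int(1+|v|^p)\,|k-k'|(\Pi,v)\,\d v\le\eta.$$
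Let $\pi'$ be the image of $k'(\xi_n^x,v)\,\mu(\d x)\,\d v$ under $(x,v)\mapsto(x,v\cdot x)$. By the invariance of $\mu$, its marginal densities are
$$\pi_1'(x)=\int k'(\xi_n^x,v)\,\d v,\qquad\pi_2'(y)=\int k'(\xi_n^{(-v)\cdot y},v)\,\d v.$$
Also $f_n(y)=(1+o(1))(\omega_\delta*\xi_n^y)(0)$. Proposition \ref{micro} and \eqref{balance} show that $\|\pi_1'-1\|_1$ and $\|\pi_2'-f_n\|_1$ are at most $\eta+o(1)$. They also show that $\int(\rho/\ell)^p\,\d\pi'\le\E|V'|^p+\eta+o(1)$.

\emph{Step 2: truncation.} Let $\pi$ be $\pi'$ multiplied by
$$\Big(1\wedge\frac1{\pi_1'(x)}\Big)\Big(1\wedge\frac{f_n(y)}{\pi_2'(y)}\Big)\1_{\{Q_L\mu_n(y)\le2\}}.$$
Then $\pi_1\le1$ and $\pi_2\le f_n$. By Proposition \ref{micro}(ii) with $q$ large, $\int_{\{Q_L\mu_n>2\}}f_n\,\d\mu\le C_\delta\eta$. So the mass removed is at most $C_\delta\eta$. The nonnegative functions $f_n-\pi_2$ and $1-\pi_1$ thus have $L^1$ norm at most $C_\delta\eta$. From $\|h\|_p^{2p}\le\|h\|_1\|h\|_{2p-1}^{2p-1}$, their $L^p$ norms are at most $C_\delta L^{-2}$. Lemma \ref{transport}(ii) and \eqref{large} now give
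\begin{equation}\label{left}
\|(f_n-\pi_2)-(1-\pi_1)\|_*\le C_\delta L^{-1}+CL^{-1/4}+\|Q_L(\pi_2-\pi_1)\|_*.
\end{equation}
Split $\pi=\pi^>+\pi^\le$ according to whether $|v|>R$ or $|v|\le R$.

\emph{Step 3: long displacements.} By the indicator in Step 2 and \eqref{heat}, every ball of radius $L\ell/4$ has $\pi_2$-mass at most $C(L\ell)^d$. Hence $Q_L\pi_2\le C$, with $C$ independent of $L$ and $R$. Translate both coordinates of $\pi^>$ by the same heat-distributed element. This preserves the cost and gives the marginals $Q_L\pi_1^>$ and $Q_L\pi_2^>$. By Lemma \ref{transport}(iii),
$$\|Q_L(\pi_2^>-\pi_1^>)\|_*^p\le C\big(\E[|V'|^p\1_{\{|V'|>R\}}]+\eta+o(1)\big).$$

\emph{Step 4: short displacements.} Let $k_n(x,v)\le C_\delta$ be the density of $\pi$ in the variables $(x,v)$, and let $u_n(x)=\int_{|v|\le R}v\,k_n(x,v)\,\d v$. Suppose that $\ell\|\nabla\psi\|_{p'}\le1$. Then $\ell^2\|\nabla^2Q_L\psi\|_1\le C/L$ by \eqref{heat}. Taylor's formula along $s\mapsto(sv)\cdot x$ gives
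$$\int\big(Q_L\psi(y)-Q_L\psi(x)\big)\,\d\pi^\le=\int\ell\,\nabla\psi\cdot Q_Lu_n\,\d\mu+O_{\delta,R}(1/L).$$
Therefore $\|Q_L(\pi_2^\le-\pi_1^\le)\|_*\le\|Q_Lu_n\|_p+C_{\delta,R}/L$.

Put $u(\Pi)=\int_{|v|\le R}v\,k(\Pi,v)\,\d v$, and let $\gamma_L$ be the Euclidean heat kernel at time $L^2$. Replacing $k_n$ by $k'$, passing to the limit by Proposition \ref{micro}(i), and then replacing $k'$ by $k$, we get
$$\limsup_{n\to\infty}\|Q_Lu_n\|_1\le\E\Big|\int u(\Pi-v)\gamma_L(v)\,\d v\Big|+C_{\delta,R}\,\eta.$$
Since $V'$ is symmetric, $\E u(\Pi)=0$. By the mean ergodic theorem, the right side tends to $0$ as $L\to\infty$. As $|u_n|\le R$, the same holds with the $L^p$ norm on the left.

Taking $R$, then $L$, then $n$ large makes the right side of \eqref{left} at most $\vv$.
\end{proof}

As in \cite{GT}, we keep a small amount of uniform mass in reserve to carry the remainder. Transport by $(1-\vv)\pi$. The remaining densities are $1-(1-\vv)\pi_1\ge\vv$ and $f_n-(1-\vv)\pi_2$. Their difference is
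$$(1-\vv)\big((f_n-\pi_2)-(1-\pi_1)\big)+\vv(f_n-1),$$
whose norm $\|\cdot\|_*$ is at most $C_\delta\vv$. By Lemma \ref{transport}(i), they can be coupled at rescaled cost $C_\delta\vv^{1-p}\vv^p$. Hence $w_p(f_n,\mu)^p\le\E|V'|^p+C_\delta\vv$ for large $n$. Since $w_p(f_n,\mu_n)\le\delta$, letting $\vv\to0$ and then $\delta\to0$ gives
$$\limsup_{n\to\infty}w_p(\mu_n,\mu)\le c_{d,p}(\theta).$$

\subsection{Upper bound in Theorem \ref{TH2} for $p=\infty$}

Fix a realization satisfying Proposition \ref{meso} and, for large $n$, \eqref{sup}. Fix $\delta\in(0,1/2)$ and a large $L$, and put $w=1+2\delta$. In this subsection distances are measured in units of $r_n$, and $A^w$ denotes the open $w$-neighborhood of $A$. Set
$$f_n=A_{\delta r_n}\mu_n,\qquad\lambda=r_n^{-d}\mu,\qquad\zeta=f_n\lambda.$$
We show that for large $n$, $\zeta$ and $\lambda$ can be coupled within distance $w$. This gives $\W_\infty(\mu_n,\mu)\le(1+3\delta)r_n$, as required. The constants below do not depend on $L$.

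\medskip
\emph{Step 1: small sets.} Let $A$ be a nonempty Borel set of diameter at most $4L^3$. The Brunn--Minkowski inequality in an exponential chart gives, uniformly in $A$,
$$\lambda(A^w)^{1/d}\ge\lambda(A)^{1/d}+w\,v_d^{1/d}-o(1).$$
Raise this to the power $d/2>1$. For large $n$ we get $\sqrt{\lambda(A^w)}\ge\sqrt{\lambda(A)}+w\sqrt{v_d}$. Proposition \ref{meso}, applied to $A$ and to $A^w$, then yields
\begin{equation}\label{hall}
\lambda(A^w)-\zeta(A)\ge\delta^2v_d,\qquad\zeta(A^w)-\lambda(A)\ge\delta^2v_d.
\end{equation}
Applied to $A\cap\{f_n>1\}$ and $A\cap\{f_n<1\}$, it also yields
\begin{equation}\label{L1}
\int_A|f_n-1|\,\d\lambda\le C\big(1+\sqrt{\lambda(A)}\big).
\end{equation}

\emph{Step 2: an almost extremal pair.} By Strassen's theorem \cite{St}, the coupling exists if
$$\mathcal D(E,F):=\zeta(E)+\lambda(F)-\lambda(G)\le0$$
for all Borel sets $E,F$ at distance at least $w$ from each other. Suppose that this fails. Choose such a pair with $\mathcal D(E,F)>0$ and $\mathcal D(E,F)>\sup\mathcal D-\delta^2v_d$. Both sets are nonempty. Enlarging first $F$ and then $E$, we may assume that $F=G\setminus E^w$ and $E=G\setminus F^w$. In particular both are closed. Let
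$$\Gamma=G\setminus(E\cup F)=E^w\cap F^w.$$
Then
\begin{equation}\label{deficit}
\mathcal D(E,F)=\int_E(f_n-1)\,\d\lambda-\lambda(\Gamma).
\end{equation}

\emph{Step 3: $\Gamma$ is large near each of its points.} Let $x\in\Gamma$. Join $x$ to $E$ and to $F$ by geodesics shorter than $w$. Some point on them is at distance $w/2$ from $E$. Hence $\Gamma\cap B(x,2w)$ contains a ball of radius $w/2$.

We claim that for $w\le s\le L^3$, the shell $\{s\le\rho(x,\cdot)\le s+w\}$ meets $\Gamma$. Otherwise the shell, being connected, lies in $E$ or in $F$. Suppose that it lies in $F$. Then $A=E\cap B(x,s)$ is nonempty. The set $A^w$ is disjoint from $F$, and so it is contained in $B(x,s)$. Hence $E\setminus A$ and $F\cup A^w$ are still at distance at least $w$. By \eqref{hall}, passing to this pair increases $\mathcal D$ by at least $\delta^2v_d$, a contradiction. If the shell lies in $E$, use $A=F\cap B(x,s)$ and the pair $(E\cup A^w,F\setminus A)$ instead.

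These two observations give $\lambda(\Gamma\cap B(x,L^3))\ge cL^3$ for every $x\in\Gamma$. A maximal $2L^3$-separated subset of $\Gamma$ therefore has $k\le CL^{-3}\lambda(\Gamma)$ points, and $\Gamma$ splits into $k$ sets of diameter at most $4L^3$. By \eqref{L1} and the Cauchy--Schwarz inequality,
\begin{equation}\label{gamma}
\sup_{g\in G}\int_{g\Gamma}|f_n-1|\,\d\lambda\le C\big(k+\sqrt{k\lambda(\Gamma)}\big)\le CL^{-3/2}\lambda(\Gamma).
\end{equation}

\emph{Step 4: conclusion.} Let $\psi=(1-\rho(\cdot,E)/w)_+$. Then $|\psi-\1_E|\le\1_\Gamma$, and $|\nabla\psi|\le\1_\Gamma$ almost everywhere. With $P=P_{L^2r_n^2}$, write
$$\int_E(f_n-1)\,\d\lambda=\int(f_n-1)(\1_E-\psi)\,\d\lambda+\int(f_n-1)(\psi-P\psi)\,\d\lambda+\int(Pf_n-1)\psi\,\d\lambda.$$
By \eqref{gamma}, the first term is at most $CL^{-3/2}\lambda(\Gamma)$. By \eqref{path} and \eqref{gamma}, the second is at most $CL\cdot L^{-3/2}\lambda(\Gamma)$. By Lemma \ref{transport}(ii) and \eqref{sup}, the third is at most
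$$C\sum_{j\ge0}(2^jL)^{1-d/2}\lambda(\Gamma)\le CL^{-1/2}\lambda(\Gamma).$$
For $L$ large, the total is at most $\lambda(\Gamma)$. By \eqref{deficit} this contradicts $\mathcal D(E,F)>0$, and the proof is complete.

\section{Lower bounds}\label{S5}

\subsection{Lower bound in Theorem \ref{TH3}}

The bound $\W_1(\mu_n,\mu)\ge cn^{-1/d}$ always holds, since $n$ balls of radius $2cn^{-1/d}$ cover at most half of $G$. Let $0<\kappa<\kappa_*$. Adaptedness gives $\E\chi(X_1)\ne1$ for $\chi\ne1$, so there are characters with $\Lip(\chi)\to\infty$ and $|1-\E\chi(X_1)|\le\Lip(\chi)^{-\kappa}$. Take $n=\lfloor\Lip(\chi)^\kappa/2\rfloor$. Then $|1-\E\chi(S_j)|\le1/2$ for $j\le n$, and the Kantorovich duality gives
$$\E[\W_1(\mu_n,\mu)]\ge\frac{|\E\mu_n(\chi)|}{\Lip(\chi)}\ge\frac1{2\Lip(\chi)}\ge cn^{-1/\kappa}.$$
This finishes the proof of Theorem \ref{TH3}.

\subsection{Lower bound in Theorem \ref{TH2} for finite $p$}

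We keep the realization and the notation of Section \ref{S42}. Let $(x,y)$ be distributed according to an optimal coupling of $\mu$ and $\mu_n$. Write $y=V_n\cdot x$ with $|V_n|=\rho(x,y)/\ell$. By \eqref{apriori}, the vectors $V_n$ are tight. Pass to a subsequence that realizes $\liminf w_p(\mu_n,\mu)$ and along which $(\xi_n^x,V_n)$ converges in law to a pair $(\Pi,V)$. Then $\xi_n^y$ converges in law to $\Pi-V$.

On the other hand, for bounded continuous $F$, a change of variables in the chart gives
$$\int F(\xi_n^y)\,\d\mu_n(y)=\iint F(\xi_n^{v\cdot x})\,\omega(v)\,\xi_n^x(\d v)\,\d\mu(x)+o(1).$$
The inner integral is uniformly integrable by Proposition \ref{micro}(ii). So the right side converges to $\E\int F(\Pi-v)\omega(v)\,\Pi(\d v)=\E F(\Pi^0)$. Thus $V$ is an extra head scheme, and Fatou's lemma gives
$$c_{d,p}(\theta)\le(\E|V|^p)^{1/p}\le\liminf_{n\to\infty}w_p(\mu_n,\mu)<\infty.$$
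Every extra head scheme points to an atom of $\Pi$, so $|V|$ is at least the distance from the origin to the nearest atom. Hence $c_{d,p}(\theta)>0$, and \eqref{finite} is proved.

\subsection{Lower bound in Theorem \ref{TH2} for $p=\infty$}

Since $\W_\infty(\mu_n,\mu)\ge h_n$, it remains to show that $\liminf h_n/r_n\ge1$ almost surely. Fix $a\in(0,1)$, and choose at least $cn/\log n$ disjoint balls of radius $r=ar_n$. Put $\vv=(1-a^d)/2$ and $J=\lceil n^{\vv/2}\rceil$. Choose $\eta>0$ so small that, for large $n$,
$$Jn^{-\vv}+Jr^d+J^{-b}+(t')^{-1/\sigma}/r\le n^{-3\eta},\qquad\text{where }t'=n^{1-2\eta}.$$
Let $t=\lceil n^{1-\eta}\rceil$ and $s=t\,v_dr^d$, so that $s$ has order $n^{-\eta}\log n$. Let $Y_i$ be the number of balls not visited by time $it$. Set $\Delta_i=1-Y_{i+1}/Y_i$ if $Y_i\ge n^\vv$, and $\Delta_i=0$ otherwise. Write $\E_i$ for the conditional expectation given the first $it$ steps.

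Suppose that $Y_i\ge n^\vv$. Count the first $J$ steps trivially, and apply \eqref{visits} to each unvisited ball for the later steps. From any starting point, the expected number of visits to these balls in $l$ steps is then at most
\begin{equation}\label{union}
CY_i\,(lr^d+n^{-3\eta}).
\end{equation}
By \eqref{khas}, $\E_i\Delta_i^2\le Cs^2$.

For the first moment, apply Lemma \ref{mixing}(ii) at time $it$ with the parameter $t'$. By \eqref{union}, the first $\tau_{t'}$ steps contribute $o(s)$ to $\E_i\Delta_i$. The event $\{\delta_{t'}>r/\log n\}$ also has probability $o(s)$. Outside this event, a ball is visited later in the block only if the stationary walk $Z'$ visits the concentric ball $B'$ of radius $r(1+1/\log n)$ within $t$ steps. Decomposing according to the last visit, this has probability at most
$$\mu(B')\sum_{j=1}^t\P(S_l\ne e\text{ for }1\le l\le t-j)=(1-\theta+o(1))\,s.$$
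Hence $\E_i\Delta_i\le(1-\theta+o(1))s$.

Now sum over $0\le i<\lceil n/t\rceil$. We have
$$\sum_i\E_i\Delta_i\le(a^d+o(1))\log n,\qquad\sum_i\E\Delta_i^2\le Cn^{-\eta}\log^2n.$$
By the inequalities of Chebyshev and Markov, with probability $1-O(n^{-\eta/2})$,
$$\sum_i\Delta_i\le(a^d+o(1))\log n\qquad\text{and}\qquad\sum_i\Delta_i^2\le\frac14.$$
On this event $Y_0\prod_i(1-\Delta_i)\ge n^{1-a^d-o(1)}>n^\vv$. So $Y_i$ never falls below $n^\vv$, and $h_n\ge ar_n$.

Apply the Borel--Cantelli lemma along $n_k=k^{\lceil4/\eta\rceil}$. Since $h_n$ is nonincreasing and $r_{n_{k+1}}/r_{n_k}\to1$, we obtain $\liminf h_n/r_n\ge a$ almost surely. Letting $a\to1$ proves \eqref{infinite}, and completes the proofs of Theorems \ref{TH2} and \ref{TH1}.

\begin{thebibliography}{99}

\bibitem{AST} L. Ambrosio, F. Stra, D. Trevisan, \emph{A PDE approach to a 2-dimensional matching problem}, Probab. Theory Relat. Fields 173 (2019), 433--477.

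\bibitem{BaBo} F. Barthe, C. Bordenave, \emph{Combinatorial optimization over two random point sets}, S\'eminaire de Probabilit\'es XLV, Lecture Notes in Math. 2078, Springer, 2013, 483--535.

\bibitem{BdS} Y. Benoist, N. de Saxc\'e, \emph{A spectral gap theorem in simple Lie groups}, Invent. Math. 205 (2016), 337--361.

\bibitem{BB} I. Berkes, B. Borda, \emph{On the discrepancy of random subsequences of $\{n\alpha\}$}, Acta Arith. 191 (2019), 383--415.

\bibitem{Bor} B. Borda, \emph{Empirical measures and random walks on compact spaces in the quadratic Wasserstein metric}, Ann. Inst. Henri Poincar\'e Probab. Stat. 59 (2023), 2017--2035.

\bibitem{BG} J. Bourgain, A. Gamburd, \emph{On the spectral gap for finitely-generated subgroups of ${\rm SU}(2)$}, Invent. Math. 171 (2008), 83--121.

\bibitem{DE} A. Dvoretzky, P. Erd\H{o}s, \emph{Some problems on random walk in space}, Proc. Second Berkeley Symp. Math. Statist. Probab., 1951, 353--367.

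\bibitem{GS} N. Garc\'ia Trillos, D. Slep\v{c}ev, \emph{On the rate of convergence of empirical measures in $\infty$-transportation distance}, Canad. J. Math. 67 (2015), 1358--1383.

\bibitem{GT} M. Goldman, D. Trevisan, \emph{Convergence of asymptotic costs for random Euclidean matching problems}, Probab. Math. Phys. 2 (2021), 341--362.

\bibitem{HK} P. Haj{\l}asz, P. Koskela, \emph{Sobolev met Poincar\'e}, Mem. Amer. Math. Soc. 145 (2000), no. 688.

\bibitem{HP} A. E. Holroyd, Y. Peres, \emph{Extra heads and invariant allocations}, Ann. Probab. 33 (2005), 31--52.

\bibitem{HS} M. Huesmann, K.-T. Sturm, \emph{Optimal transport from Lebesgue to Poisson}, Ann. Probab. 41 (2013), 2426--2478.

\bibitem{HW} M. Huesmann, A. Wachtel, \emph{Asymptotic transportation cost of the optimal matching subject to different boundary conditions}, arXiv:2611.17066.

\bibitem{J} S. Janson, \emph{Random coverings in several dimensions}, Acta Math. 156 (1986), 83--118.

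\bibitem{L17} M. Ledoux, \emph{On optimal matching of Gaussian samples}, Zap. Nauchn. Sem. POMI 457 (2017), 226--264.

\bibitem{LY} P. Li, S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. 156 (1986), 153--201.

\bibitem{Peyre} R. Peyre, \emph{Comparison between $W_2$ distance and $\dot H^{-1}$ norm, and localization of Wasserstein distance}, ESAIM Control Optim. Calc. Var. 24 (2018), 1489--1501.

\bibitem{Sch} W. M. Schmidt, \emph{Badly approximable systems of linear forms}, J. Number Theory 1 (1969), 139--154.

\bibitem{SY} P. W. Shor, J. E. Yukich, \emph{Minimax grid matching and empirical measures}, Ann. Probab. 19 (1991), 1338--1348.

\bibitem{St} V. Strassen, \emph{The existence of probability measures with given marginals}, Ann. Math. Statist. 36 (1965), 423--439.

\bibitem{Var} P. P. Varj\'u, \emph{Random walks in compact groups}, Doc. Math. 18 (2013), 1137--1175.

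\bibitem{WZ} B. Wu, J.-X. Zhu, \emph{Wasserstein convergence rates for empirical measures of random subsequence of $\{n\alpha\}$}, arXiv:2411.15724.

\end{thebibliography}
\end{document}
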